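\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\partial}
\newcommand{\act}{\mathfrak{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\dist}{dist}

\begin{document}

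\title[Cellular LCH for arbitrary fronts]{Cellular Legendrian contact homology for arbitrary front singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Legendrian contact homology DGA, over $\Z/2$ and up to stable tame isomorphism, for closed Legendrians in $1$-jet spaces of every dimension, with no restriction on the types of front singularities. The input is a triangulation of the base projection, and the differential is given by a single matrix formula. Normal forms for the singularities are not used: the constants in the formula may be taken to be any solution of a system of local equations. This extends the theorem of Rutherford and Sullivan for surfaces. It follows that the DGA depends only on the topological type of the front, and that an algorithm computes it.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

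Legendrian contact homology (LCH) assigns to a closed Legendrian submanifold $L\subset J^1M$ a differential graded algebra (DGA) that is freely generated by Reeb chords, and whose differential counts holomorphic disks in $T^*M$. Its stable tame isomorphism type is a Legendrian isotopy invariant \cite{Ch,EGH,EES}. For knots, the disks can be read from a diagram. In higher dimensions they are hard to find, even when they can be traded for gradient flow trees \cite{Ek}.

For surfaces, Rutherford and Sullivan removed the analysis from the problem. They associated a cellular DGA to a polygonal decomposition of the base, and proved that it is stable tame isomorphic to the LCH DGA over $\Z/2$; see \cite[Theorem 1.1]{RS1} and \cite{RS2}. A refinement for surfaces that takes spin structures into account is described in \cite[Section 4]{RS4}. In \cite{RS3} they defined a simplicial version in all dimensions for \emph{mild} fronts, whose only singularities are cusp edges, and conjectured that it computes LCH.

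These formulas are built one singularity at a time, and so they cannot reach all Legendrians. Generic front singularities have moduli once $\dim L\geq 6$ \cite{AGV}, and they can be reduced to cusp edges only when a homotopical obstruction vanishes \cite{En,AG}; see Remark \ref{rem:Wu}. Sheaf theory offers a route that does not depend on the singularities. The works \cite{GPS,EL,AE} relate LCH with loop space coefficients to categories of sheaves, and Liu \cite{Liu} does the same for categories built from representations of LCH algebras. Those results concern quasi-isomorphism or Morita equivalence, rather than stable tame isomorphism.

In this article we define a cellular DGA in all dimensions and for all singularities. We work with \emph{front-finite} Legendrians (Definition \ref{def:finite}). These include all real analytic Legendrians whose projection to $M$ has finite fibers, and every closed Legendrian becomes front-finite after an arbitrarily small isotopy. Starting with a triangulation of the projection $L\to M$, we assign a matrix $X_s$ to each simplex $s$ of a subdivision of $M$, and set
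\begin{equation}\label{eq:intro}
\dd X_{[v_0\ldots v_k]}=\sum_{0<i<k}X_{[v_0\ldots\widehat{v_i}\ldots v_k]}+\sum_{0\leq i\leq k}X_{[v_0\ldots v_i]}X_{[v_i\ldots v_k]}.
\end{equation}
The matrices are block upper triangular, with the generators placed above the diagonal blocks. The diagonal blocks are constants, which we call \emph{local data}. They are subject only to the combinatorial conditions of Definition \ref{def:data}. We prove:

\begin{theorem}\label{thm:main}
Let $L\subset J^1M$ be a closed front-finite Legendrian of any dimension, with a compatible triangulation. Then local data exist. For every choice of local data, the cellular DGA is stable tame isomorphic to the Legendrian contact homology DGA of $L$ with coefficients in $\Z/2$.
\end{theorem}

\begin{corollary}\label{cor:main}
The stable tame isomorphism type of the LCH DGA of a front-finite Legendrian is determined by the simplicial map $L\to M$ and the order of the sheets by height, and an algorithm computes it from this information. In particular, two front-finite Legendrians have stable tame isomorphic DGAs if there are homeomorphisms $L\to L'$ and $M\to M'$ that commute with the projections and preserve the order of heights in each fiber.
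\end{corollary}

After cancellations, the generators correspond to pairs of sheets above the simplices of $M$, where singular sheets are counted with multiplicity (Proposition \ref{prop:layers}). For surfaces these are the generators of \cite{RS1}. As in \cite{RS1}, the coefficients are $\Z/2$. We do not treat signs or group ring coefficients, and we give no bound on the running time of the algorithm.

The proof does not use flow trees. We obtain a solution of \eqref{eq:intro} inside the LCH DGA by counting disks with boundary on $L$ and on approximate cotangent fibers, and we study the resulting DGA map one action window at a time. Several ideas come from earlier work. Formula \eqref{eq:intro} is the cobar formula used in \cite{RS3}. Testing a Lagrangian against fibers is the method of family Floer theory \cite{Ab} and of Viterbo's sheaf quantization \cite{Vi}. The uniqueness of local data is a simplicial form of Guillermou's description of simple microlocal sheaves \cite{Gu}. Sheaves defined only up to a small action appear in \cite{Gu,IK}.

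Section \ref{sec:back} collects background, and Section \ref{sec:def} defines the cellular DGA. In Section \ref{sec:ind} we show that it is independent of the local data. Section \ref{sec:disks} contains the holomorphic curve arguments, and Section \ref{sec:iso} completes the proof of Theorem \ref{thm:main}. In Section \ref{sec:ex} we prove Corollary \ref{cor:main} and give examples.

\section{Background}\label{sec:back}

\subsection{Differential graded algebras}
Write $\F=\Z/2$. Our DGAs are based, as in \cite[Section 2.1]{RS1}: they are unital $\F$-algebras, graded by a cyclic group, and free on a finite set of homogeneous generators. A {\bf tame} isomorphism is composed of a bijection of generating sets and graded substitutions $x\mapsto x+v$, where $v$ does not involve $x$. Graded linear changes of generators are tame. A {\bf stabilization} adjoins finitely many pairs $a,b$ with $\dd a=b$. The inclusion into a stabilization has a DGA retraction and is a quasi-isomorphism \cite{Ch}. Two DGAs are stable tame isomorphic, or {\bf equivalent}, if they have tamely isomorphic stabilizations.

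A {\bf layering} of $\A$ is an ordered partition of its generators, with linear spans $Q_1,\ldots,Q_r$, such that $\dd Q_i\subset Q_i+\A_{<i}$. Here $\A_{<i}$ is the unital subalgebra generated by the earlier layers. The $Q_i$-component of $\dd$ makes $Q_i$ a complex. A DGA map is {\bf layered} if it sends $Q_i$ into $Q_i'+\A'_{<i}$, and it then induces chain maps $Q_i\to Q_i'$.

\begin{lemma}\label{lem:layer}
Let $\A$ be layered.
\begin{enumerate}
\item If $Q_i$ is acyclic for $i>i_0$, then after a tame change of the generators in these layers, $\A$ is a stabilization of $\A_{\leq i_0}$.
\item After a layered tame change of generators, $\A$ is a stabilization of a layered DGA $\A^{\min}$ whose layers are the $H(Q_i)$.
\item If a layered map $\A\to\A'$ induces quasi-isomorphisms on all layers, then $\A$ and $\A'$ are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of each complex $Q_i$ consisting of pairs $a\mapsto b$ and of cycles $c$ that give a basis of $H(Q_i)$. Replace each generator $b$ by $\dd a$. This proves (1).

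For (2), suppose inductively that $\A_{<i}$ is a stabilization of $\A^{\min}_{<i}$. Each $\dd c$ is a cycle in $\A_{<i}$, so $\dd c+\dd v\in\A^{\min}_{<i}$ for some $v\in\A_{<i}$. Replace $c$ by $c+v$.

In (3), the composition $\A^{\min}\to\A\to\A'\to\A'^{\min}$ is layered and bijective on layers. It is a linear change of generators followed by triangular substitutions, so it is a tame isomorphism.
\end{proof}

\begin{lemma}\label{lem:retract}
If a layered DGA $\C$ is a DGA retract of a stabilization of $\F$, then $\C$ is equivalent to $\F$.
\end{lemma}

\begin{proof}
On a stabilization of $\F$, let $\varepsilon$ be the constant term. Define $P$ on words by changing an initial letter $b$ to its partner $a$, and sending all other words to $0$. Composing with the inclusion and the retraction, we obtain an augmentation $\varepsilon$ of $\C$ and a map $P:\C\to\C$ with
\[
\dd P+P\dd=\mathrm{id}+\varepsilon,\qquad P(uv)=P(u)v+\varepsilon(u)P(v).
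\]
After a linear change in each layer and the addition of constants, the row vector $\mathbf x$ of generators satisfies $\varepsilon(\mathbf x)=0$ and $\dd\mathbf x=\mathbf xA$, where $A$ is a strictly upper triangular matrix over $\C$. From $\dd^2=0$ we get $\dd A=A^2$.

Form $\widehat\C$ by adjoining generators $\widehat{\mathbf x}$ with $\dd\widehat{\mathbf x}=\mathbf x+\widehat{\mathbf x}A$. The pairs $\{\widehat x_i,x_i\}$ are acyclic layers, so $\widehat\C$ is equivalent to $\F$. Now put $g=I+P(A)$. We have
\[
\dd(\widehat{\mathbf x}+P\mathbf x)=(\widehat{\mathbf x}+P\mathbf x)A,\qquad \dd g=gA+\varepsilon(A)g.
\]
Thus $\mathbf w=(\widehat{\mathbf x}+P\mathbf x)g^{-1}$ satisfies $\dd\mathbf w=\mathbf w\,\varepsilon(A)$. Replacing $\widehat{\mathbf x}$ by $\mathbf w$ is tame, since $g$ is unipotent. The sub-DGA generated by $\mathbf w$ has a linear differential and is a retract of $\widehat\C$, so the span of $\mathbf w$ is acyclic. Hence $\widehat\C$ is also tamely isomorphic to a stabilization of $\C$.
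\end{proof}

\subsection{Legendrian submanifolds}
Let $M$ be a closed connected $n$-manifold, and let $L\subset J^1M$ be a closed embedded Legendrian for the form $dz-y\,dx$. [An open base such as $\R^n$ can be replaced by the double of a compact neighborhood of the projection of $L$. This does not change LCH, since after $(y,z)$ is scaled down, monotonicity keeps all disks above the neighborhood.] Write $\pi:L\to M$ for the projection. A point of $L$ is {\bf regular} if it is a regular point of $\pi$.

Simplices of $M$ and $L$ are taken to be open. We write $\sigma\leq\tau$ if $\sigma$ is a face of $\tau$, and $\st\sigma$ for the open star. A {\bf compatible triangulation} is a pair of topological triangulations of $L$ and $M$ with two properties. First, $\pi$ is simplicial and is injective on each simplex. The simplices $e$ that map onto $\sigma$ form the set $L(\sigma)$ of {\bf sheets} above $\sigma$, and each has a height function $z_e:\overline\sigma\to\R$. Second, for $e,e'\in L(\sigma)$, one of $z_e>z_{e'}$, $z_e=z_{e'}$, $z_e<z_{e'}$ holds on all of $\sigma$.

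We write $e\succ e'$, $e\sim e'$, $e\prec e'$ in these three cases. \emph{The notation $e\succeq e'$ means that $e\succ e'$ or $e=e'$.} For $\sigma\leq\tau$ and $e\in L(\tau)$, let $e|_\sigma$ be the face of $e$ above $\sigma$. By continuity, $e|_\sigma\succ e'|_\sigma$ implies $e\succ e'$. The set $\pi^{-1}(\st\sigma)$ is the disjoint union of the $\st e$ with $e\in L(\sigma)$. Since $L$ is embedded, $\succ$ totally orders the sheets above an $n$-simplex.

\begin{definition}\label{def:finite}
The Legendrian $L$ is {\bf front-finite} if:
\begin{enumerate}
\item[(F1)] It has a compatible triangulation.
\item[(F2)] For each $(x_0,y_0,z_0)\in L$, we have $z-z_0-y_0(x-x_0)=o(|x-x_0|)$ as $(x,y,z)\in L$ approaches this point.
\item[(F3)] The pairs $(p,q)\in L\times_ML$ with $p$ not regular form a countable union of submanifolds of $L\times L$ of dimension less than $n$.
\end{enumerate}
\end{definition}

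For the generic surfaces of \cite{RS1}, these conditions can be read from the normal forms. In general we have the following.

\begin{proposition}\label{prop:generic}
\begin{enumerate}
\item If $L$ is real analytic and $\pi$ has finite fibers, then $L$ is front-finite.
\item Front-finite Legendrians are $C^\infty$-dense.
\item After an isotopy that preserves (F1)--(F3), the map $\pi$, and the order of heights, a front-finite Legendrian is chord generic and its Reeb chords end at regular points.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We use subanalytic triviality, triangulation and curve selection \cite{DM}. Triangulate $M$ so that above each simplex $L$ is a finite disjoint union of continuous sections whose height differences have constant sign. Each section extends continuously to the closed simplex, since its set of limit values at a boundary point is finite and connected. Above a face, the extension is one of the sections there. One barycentric subdivision gives (F1).

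If (F2) fails, it fails along an analytic arc in $L$ with parameter $t$. On this arc, $z-z_0-y_0(x-x_0)=\int(y-y_0)\,dx$ is zero or vanishes to higher order in $t$ than $x-x_0$, a contradiction. The set in (F3) is subanalytic and maps with finite fibers to the critical values of $\pi$, so its dimension is less than $n$.

(2) Locally, a fiber of $\pi$ is the critical set of a member of a generating family. Infinite Milnor number is a condition of infinite codimension \cite{To}. By jet transversality, all Milnor numbers are finite for an open dense set of Legendrians, and then the fibers are finite. Real analytic Legendrians are dense \cite[Corollary 6.25]{CE}, so (1) applies.

(3) A diffeomorphism $(x,z)\mapsto(x,h(x,z))$ near the identity lifts to $J^1M$ by $y\mapsto h_x+h_zy$, and it preserves the listed properties. The $1$-jets of $h$ at distinct heights can be varied independently. For generic $h$, the $n$ equations for a Reeb chord therefore have no solution on the set in (F3) and are transverse on pairs of regular points. Likewise, the Lagrangian projection has no triple points.
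\end{proof}

From now on $L$ is as in (3), and a compatible triangulation is fixed.

A {\bf Maslov potential} on an open subset of $L$ is a function on its regular points that locally agrees, up to a constant, with the fiberwise Morse index of a generating family. Integer-valued potentials exist on each $\st e$, and are unique up to a constant. They are constant on each $n$-simplex, because local Morse homology is invariant under deformation. We fix a potential $\mu$ on all of $L$ with values in $\Z/m(L)$, where $m(L)$ is the Maslov number.

\subsection{Local systems}
Let $W$ be a finite ordered simplicial complex. Its simplices are closed, and are written $s=[v_0\ldots v_k]$. Given finite-dimensional graded vector spaces $V_v,V'_v$ at the vertices, a {\bf cochain} is a collection of maps $\phi_s:V_{v_k}\to V'_{v_0}$. It has degree $i$ if each $\phi_s$ has degree $i-k$. Set
\[
(\delta\phi)_s=\sum_{0<i<k}\phi_{[v_0\ldots\widehat{v_i}\ldots v_k]},\qquad
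(\phi\psi)_s=\sum_{0\leq i\leq k}\phi_{[v_0\ldots v_i]}\psi_{[v_i\ldots v_k]}.
\]
The product is associative, and $\delta$ is a derivation with $\delta^2=0$.

A {\bf local system} (cf.\ \cite{BS}) is a degree $1$ cochain $K$ from $V$ to itself such that $\delta K+KK=0$, and such that the resulting chain maps $K_{[v_0v_1]}:(V_{v_1},K_{[v_1]})\to(V_{v_0},K_{[v_0]})$ are quasi-isomorphisms. Cochains between two local systems form a complex $\Hom(K,K')$, with
\[
D\phi=\delta\phi+K'\phi+\phi K.
\]
The trivial local system $\mathbf 1$ has $V_v=\F$, and is $1$ on edges and $0$ on other simplices. We write $C(W;K)=\Hom(\mathbf 1,K)$. Cochains pull back along weakly order preserving simplicial maps $\rho$, with value $0$ on collapsed simplices. For a local system, $\rho^*K$ is instead the identity on collapsed edges.

Suppose that $W$ is contractible, and let $H(K)$ be the cohomology of $K$ at a vertex. For subcomplexes $Y_0\subset Y$, the cochains on $Y$ that vanish on $Y_0$ form a complex $\Hom(K,K')_{(Y,Y_0)}$. Filtering it by $\dim s$ gives a spectral sequence with
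\begin{equation}\label{eq:ss}
E_2=H^*(Y,Y_0;\F)\otimes\Hom(H(K),H(K')).
\end{equation}
This is natural for pullback and for multiplication by cocycles.

\subsection{Sheaves}
We use the microsupport $\MS$ of Kashiwara and Schapira \cite{KS} for complexes of sheaves of $\F$-vector spaces on manifolds. See \cite{RoS,GV} for unbounded complexes. We need three standard facts.

\begin{enumerate}
\item[(S1)] The complexes with microsupport in a given closed conic set are stable under cones, products and colimits. A complex is locally constant if and only if its microsupport lies in the zero section.
\item[(S2)] On an open subset of a vector space, call $F$ {\bf monotone} in the direction $u$ if $\langle\xi,u\rangle\geq0$ on $\MS(F)$. This holds if and only if it holds for the restriction of $F$ to each line parallel to $u$. [Apply the cut-off lemma \cite[Propositions 3.5.4 and 5.2.3]{KS}. After truncating $F$ to a half-space, proper base change applies to the cut-off functor.] On a line, the condition says that each stalk maps isomorphically to the germs of sections on the open half-line ahead of it.
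\item[(S3)] For bounded $F,F'$, the complex $\mu hom(F,F')$ is supported in $\MS(F)\cap\MS(F')$. If, away from the zero section, both microsupports lie in a conic Lagrangian submanifold, then it is locally constant on that submanifold \cite[Corollaries 5.4.10 and 6.4.3]{KS}. If $R\Gamma_c(B;F)=0$ for a basis of neighborhoods $B$ of a point $m$, then the stalk $R\mathcal Hom(F,F')_m$ is the cohomology of $\mu hom(F,F')$ on $T^*_m\setminus0$. [The remaining term of Sato's triangle vanishes at $m$; see \cite[Propositions 3.1.15 and 4.4.2]{KS}.]
\end{enumerate}

The next lemma takes the place of normal forms.

\begin{lemma}\label{lem:slope}
Let $F$ be defined near $m_0\in\R^n\times\R$, monotone in the direction $\partial_z$, and locally constant off a closed set $\Sigma$. Let $y_0\in\R^n$. Suppose that for each $\kappa>0$, every $(x,z)\in\Sigma$ close enough to $m_0$ has a neighborhood in $\Sigma$ on which $|z'-z-y_0(x'-x)|\leq\kappa|x'-x|$. Then the fiber of $\MS(F)$ at $m_0$ lies in $\R_{\geq0}(dz-y_0\,dx)$.
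\end{lemma}

\begin{proof}
Let $u$ be a vector on which $dz-y_0\,dx$ is positive. For small $\kappa$, both $u$ and $\partial_z$ lie in the convex cone $\{z-y_0x>\kappa|x|\}$. Near $m_0$, lines in these directions meet $\Sigma$ discretely. For $m\in\Sigma$ near $m_0$, consider a small closed planar sector with vertex $m$ and edges in the directions $u$ and $\partial_z$. It meets $\Sigma$ only at $m$, so $F$ has the same sections on the punctured sector as on either punctured edge. The stalk $F_m$ maps isomorphically to the sections on the punctured vertical edge, and hence to those on the other edge. By (S2), $F$ is monotone in the direction $u$ near $m_0$. Now let $u$ vary.
\end{proof}

\section{Definition of the cellular DGA}\label{sec:def}

\subsection{Handle complexes}
A {\bf flag} is a non-empty chain of simplices of $M$. A {\bf handle complex} is a finite ordered simplicial complex $W$, covered by subcomplexes $W_\sigma$ indexed by the simplices of $M$, such that $W_{\mathbf c}=\bigcap_{\sigma\in\mathbf c}W_\sigma$ is contractible when $\mathbf c$ is a flag and is empty otherwise. For a simplex $s$ of $W$, the $\sigma$ with $s\subset W_\sigma$ form a flag. We denote its smallest member by $\lambda(s)$ and its largest by $\nu(s)$.

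The {\bf standard} handle complex is the second barycentric subdivision of $M$. Its vertices are the flags, ordered by reverse inclusion, and $W_\sigma$ is spanned by the flags containing $\sigma$. These are the usual handles of a triangulation.

We write $W_{\geq\tau}=\bigcup_{\rho\geq\tau}W_\rho$, and similarly $W_{>\tau}$ and $W_{<\tau}$. If each member of a set $S$ of simplices forms a flag together with $\mathbf c$, then the nerve theorem gives
\begin{equation}\label{eq:nerve}
W_{\mathbf c}\cap\bigcup_{\rho\in S}W_\rho\ \simeq\ \text{the order complex of }S.
\end{equation}
This is contractible if $S$ has a least element. Also, $\dd_-W_\sigma:=W_\sigma\cap W_{<\sigma}$ is homotopy equivalent to the boundary of $\sigma$.

\subsection{Local data}
Suppose that each vertex $v$ of $W$ is given a finite set $B_v$, and that each $p\in B_v$ is labeled by a sheet above $\nu(v)$. For $\sigma\leq\nu(v)$, let $p|_\sigma$ be the face of the label above $\sigma$. We abbreviate $p|_\sigma\succ q|_\sigma$ to $p\succ_\sigma q$, and likewise for $\succeq$ and $\sim$.

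Suppose also that each $p$ has an integer degree relative to a Maslov potential on the star of its label, so that adding $1$ to the potential adds $1$ to the degree. The global potential then determines a degree $\mu(p)\in\Z/m(L)$.

\begin{definition}\label{def:data}
{\bf Local data} $K$ consist of such sets $B_v$ and, for each $\sigma$ and $e\in L(\sigma)$, a local system $K^e$ on $W_\sigma$. Its vector space at $v$ has basis $\{p\in B_v: p|_\sigma=e\}$, and is $\Z$-graded by a potential on $\st e$. We require:
\begin{enumerate}
\item[(D1)] If $\sigma<\tau$ and $s\subset W_\sigma\cap W_\tau$, then the matrix entry $K^e_s(p,q)$ vanishes unless $p\succeq_\tau q$, and it equals $K^f_s(p,q)$ when $p|_\tau=q|_\tau=f$.
\item[(D2)] If $\dim e=n$, then $H(K^e)$ is one-dimensional, and its degree is the value of the potential on $e$.
\end{enumerate}
The {\bf multiplicity} of a sheet is $r(e)=\dim H(K^e)$.
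\end{definition}

One can think of $K^e$ as the Morse complex of the critical points of a generating family that collide along $e$. Condition (D1) says that it acquires a filtration by height when they move apart.

\subsection{The algebra and its differential}
A {\bf triple} $(s,p,q)$ consists of a simplex $s=[v_0\ldots v_k]$ of $W$ and elements $p\in B_{v_0}$, $q\in B_{v_k}$. The {\bf cellular DGA} $\A(K)$ has a generator $x^s_{pq}$ for each triple with $p\succ_{\lambda(s)}q$, of degree
\begin{equation}\label{eq:degree}
\mu(p)-\mu(q)+\dim s-1.
\end{equation}
Collect the generators into matrices
\[
X_s(p,q)=\begin{cases}
x^s_{pq}&\text{if }p\succ_{\lambda(s)}q,\\
K^e_s(p,q)&\text{if }p|_{\lambda(s)}=q|_{\lambda(s)}=e,\\
0&\text{otherwise.}
\end{cases}
\]
The differential is defined entry by entry by \eqref{eq:intro}, that is, by
\begin{equation}\label{eq:MC}
\dd X=\delta X+XX.
\end{equation}

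\begin{theorem}\label{thm:d2}
Equation \eqref{eq:MC} defines a differential of degree $-1$ on $\A(K)$.
\end{theorem}

\begin{proof}
Condition (D1) implies the following, for \emph{every} $\tau$ with $s\subset W_\tau$:
\begin{equation}\label{eq:shape}
\begin{gathered}
X_s(p,q)=0\ \text{ unless } p\succeq_\tau q,\\
X_s(p,q)=K^f_s(p,q)\ \text{ if } p|_\tau=q|_\tau=f.
\end{gathered}
\end{equation}
Apply this to the faces of $s$, with $\tau=\lambda(s)$. It shows that $(\delta X+XX)_s$ is block triangular with diagonal blocks $(\delta K^e+K^eK^e)_s=0$. So its non-zero entries occur only where $X_s$ has a generator, and $\dd$ is well defined. The constant entries also have degree \eqref{eq:degree}, so $\dd$ has degree $-1$. Finally,
\[
\dd^2X=\delta(\delta X+XX)+(\delta X+XX)X+X(\delta X+XX)=0.\qedhere
\]
\end{proof}

A DGA map $\A(K)\to\A'$ is the same as a cochain with entries in $\A'$, of degrees \eqref{eq:degree}, that satisfies \eqref{eq:MC} and \eqref{eq:shape}.

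\subsection{Ordering of generators}
We say that $x^s_{pq}$ lies above $\sigma=\lambda(s)$ and belongs to the pair $(e,e')=(p|_\sigma,q|_\sigma)$. List the simplices of $M$ by increasing dimension. Order the generators first by $\sigma$, and then by the value of $z_e-z_{e'}$ at the barycenter of $\sigma$.

\begin{proposition}\label{prop:layers}
This ordering is a layering of $\A(K)$. Each layer is a direct sum, over its pairs $e\succ e'$, of the duals of the complexes
\begin{equation}\label{eq:layer}
\Hom(K^{e'},K^e)_{(W_\sigma,\dd_-W_\sigma)}.
\end{equation}
Hence $\A(K)$ is equivalent to a DGA with $r(e)r(e')$ generators for each simplex $\sigma$ of $M$ and each pair $e\succ e'$ in $L(\sigma)$.
\end{proposition}

\begin{proof}
A face $s'$ of $s$ has $\lambda(s')\leq\sigma$, with equality unless $s'\subset\dd_-W_\sigma$. By \eqref{eq:shape}, a non-zero term $X_{s_1}(p,p')X_{s_2}(p',q)$ of $\dd x^s_{pq}$ has $e\succeq p'|_\sigma\succeq e'$. If both relations are strict, the factors are constants or earlier generators. Otherwise one factor is an entry of $K^e$ or $K^{e'}$. Together with $\delta X$, these last terms give the transpose of $D$, modulo constants and generators above proper faces of $\sigma$. The final claim follows from \eqref{eq:ss} and Lemma \ref{lem:layer}(2).
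\end{proof}

\section{Independence of local data}\label{sec:ind}

This section is devoted to the following result.

\begin{theorem}\label{thm:ind}
The equivalence class of $\A(K)$ depends neither on the handle complex nor on the local data.
\end{theorem}

\subsection{Changing the handle complex}
Let $\rho:W'\to W$ be a weakly order preserving simplicial map of handle complexes with $\rho(W'_\sigma)\subset W_\sigma$ for all $\sigma$. Pulling back each $K^e$ gives local data $\rho^*K$.

\begin{lemma}\label{lem:pull}
The DGAs $\A(\rho^*K)$ and $\A(K)$ are equivalent.
\end{lemma}

\begin{proof}
Pull back $X$ in the same way as a local system. The result satisfies \eqref{eq:MC} and \eqref{eq:shape}, so it defines a map $\A(\rho^*K)\to\A(K)$. This map is layered, and on layers it is dual to the pullback on \eqref{eq:layer}. By Mayer--Vietoris, $\rho$ is a homology isomorphism of the pairs $(W_\sigma,\dd_-W_\sigma)$. Apply \eqref{eq:ss} and Lemma \ref{lem:layer}(3).
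\end{proof}

For any two handle complexes, $\bigcup_\sigma W_\sigma\times W'_\sigma$, with the product triangulation, is a handle complex that maps to both. It therefore remains to compare local data $K$ and $K'$ on the same $W$.

\subsection{Morphisms above one simplex}
For $e_1\sim e_2$ in $L(\sigma)$, let $\M_{e_1e_2}$ be the subcomplex of $\Hom(K^{e_2},K'^{e_1})$ consisting of the cochains on $W_\sigma$ with $\phi_s(p,q)=0$ whenever $q\succ_{\nu(s)}p$.

\begin{proposition}\label{prop:local}
If $e_1\neq e_2$, then $\M_{e_1e_2}$ is acyclic. The cohomology of $\M_{ee}$ is $\F$, in degree $0$. For each $n$-simplex $f\geq e$, the diagonal $f$-block of its generator induces an isomorphism $H(K^f)\to H(K'^f)$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} {\it Sheaves from local data.}
Let $e\in L(\sigma)$. For a sheet $f\geq e$ above $\tau$, let
\[
Z_f=\{(x,z): x\in\overline\tau\cap\st\sigma,\ z\geq z_f(x)\}.
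\]
The complex $C(W_\sigma;K^e)$ has a basis of pairs $(s,p)$ with $p\in B_{v_0}$. Replace each basis element by the sheaf $\F_{Z_f}$ on $\st\sigma\times\R$, where $f=p|_{\nu(s)}$. By (D1), the differential only shrinks the set $Z_f$. Using restriction maps, we get a complex of sheaves $F^e$. It is monotone in the direction $\partial_z$.

For $x\in\tau$, the stalk of $F^e$ at $(x,z)$ is
\[
C(W_\sigma\cap W_{\geq\tau};K^{\leq z}),
\]
where $K^{\leq z}$ is the quotient of $K^e$ spanned by the $p$ for which $p|_\tau$ has height at most $z$ at $x$. By (D1) this quotient is a local system. The complex $W_\sigma\cap W_{\geq\tau}$ is contractible by \eqref{eq:nerve}. Away from the front of $\st e$, the maps to nearby stalks are restrictions to contractible subcomplexes, so $F^e$ is locally constant there.

\smallskip
\noindent{\bf Step 2.} {\it Away from the zero section, $\MS(F^e)$ lies in the cone $\Lambda_e$ of positive multiples of the covectors $dz-y\,dx$ given by points of $\st e$.}
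Let $p_0\in e$. Points of $\st e$ that lie above points near $\pi(p_0)$ are close to $p_0$. By (F2) and the finiteness of the fibers, Lemma \ref{lem:slope} applies with $y_0=y(p_0)$. This proves the claim above $\sigma$.

Now let $\tau>\sigma$. Above $\st\tau$, discarding the simplices not contained in $W_\sigma\cap W_\tau$ is a quasi-isomorphism on stalks, by \eqref{eq:nerve}. The same is true for each $F^f$ with $f\in L(\tau)$. By (D1), $F^e$ is thus an iterated extension above $\st\tau$ of the $F^f$ with $f\geq e$. The claim above $\tau$ follows from the case already proved, applied to these $f$.

\smallskip
\noindent{\bf Step 3.} {\it Morphisms of sheaves.}
Fix $x_0\in\sigma$, and let $m_0=(x_0,z_{e_1}(x_0))$. This point has a basis of neighborhoods $B=B_0\times I$, where $B_0$ is the image of $\st\sigma$ under a homothety centered at $x_0$, and $I$ is an open interval containing all heights of $\st e_1\cup\st e_2$ above $B_0$. We work in $B$, and write $F=F^{e_2}$ and $F'=F'^{e_1}$.

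We have $\RHom(\F_{Z_f},\F_{Z_{f'}})=C^*(Z_{f'},Z_{f'}\setminus Z_f)$, and $Z_{f'}$ is contractible. Suppose that $Z_{f'}\setminus Z_f$ is non-empty, and that $f'$ lies above $\tau'$. Then this set retracts vertically onto the graph of $z_{f'}$ over a set between $B_0\cap\tau'$ and $B_0\cap\overline{\tau'}$, so it is contractible too. Thus $\RHom(\F_{Z_f},\F_{Z_{f'}})$ is $\F$ when $Z_{f'}\subset Z_f$, and is zero otherwise.

It follows that $\RHom(F,F')$ is the complex of those linear maps
\[
C(W_\sigma;K^{e_2})\to C(W_\sigma;K'^{e_1})
\]
whose component at each simplex $s$ factors through a map
\[
C(W_\sigma\cap W_{\geq\nu(s)};K^{e_2})\to V'_{v_0}
\]
that does not lower heights above $\nu(s)$. Multiplication of cochains gives a chain map $\M_{e_1e_2}\to\RHom(F,F')$. Filter both sides by $\dim s$. On the graded piece for $s$, the map is precomposition with the evaluation $C(W_\sigma\cap W_{\geq\nu(s)};K^{e_2})\to V_{v_k}$. By \eqref{eq:ss}, this evaluation is a quasi-isomorphism on each quotient of the filtration by height, so it is a filtered homotopy equivalence. Hence $\M_{e_1e_2}\simeq\RHom(F,F')$. Shrinking $B$ gives $\M_{e_1e_2}\simeq R\mathcal Hom(F,F')_{m_0}$.

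\smallskip
\noindent{\bf Step 4.} {\it Microlocalization.}
The vertical fibers of $Z_f\cap B$ are half-open intervals, so $R\Gamma_c(B;F)=0$. By (S3), $\M_{e_1e_2}$ computes the cohomology of $\mu hom(F,F')$ on $T^*_{m_0}\setminus0$. Each $\Lambda_{e_i}$ meets this fiber in one ray. If $e_1\neq e_2$ the two rays differ, because $L$ is embedded, and the cohomology vanishes.

If $e_1=e_2=e$, then $\mu hom(F,F')$ is locally constant on the connected manifold $\Lambda_e$. At a regular point of an $n$-simplex $f\geq e$, Step 2 identifies $F$ and $F'$ microlocally with $F^f$ and $F'^f$. By (D2), these are the same shift of $\F_{Z_f}$. So $\mu hom(F,F')$ has rank one and lies in degree $0$. The germ of a cocycle $\phi$ at this point is the map $H(K^f)\to H(K'^f)$ induced by its $f$-block. A section that is non-zero above $m_0$ is non-zero on all of $\Lambda_e$, which proves the last claim.
\end{proof}

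\subsection{Gluing the morphisms}
Let $\PP$ be the set of pairs of sheets $d=(e_1,e_2)$ with $e_1\sim e_2$, ordered by the face relation. Give it the topology whose open sets are the upward closed sets. For $U\subset\PP$ open, let $\M(U)$ consist of the families $(\phi^d\in\M_d)_{d\in U}$ with the following property: if $d\leq d'$ lie above $\sigma\leq\tau$, then the $d'$-block of $\phi^d$ equals $\phi^{d'}$ on $W_\sigma\cap W_\tau$. By (D1), $D$ preserves this condition.

The $d$ for which a given triple $(s,p,q)$ is a basis element of $\M_d$ form a chain. Call its largest member the {\bf type} of the triple. Then $\M(U)$ is the space of functions on the triples with type in $U$. In particular, $\M$ is a complex of flabby sheaves on $\PP$.

\begin{lemma}\label{lem:glue}
There is a cocycle $\phi\in\M(\PP)$ of degree $0$ mod $m(L)$ such that $\phi^{(f,f)}$ induces an isomorphism $H(K^f)\to H(K'^f)$ for every $n$-simplex $f$.
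\end{lemma}

\begin{proof}
We first show that the projection from the stalk $\M(\PP_{\geq d})$ to $\M_d$ is a quasi-isomorphism. Let $d$ lie above $\sigma$. Filter both complexes by $\tau=\nu(s)$, and then by the height difference of $(f_1,f_2)=(p|_\tau,q|_\tau)$. Let $W_S$ be the union of the $W_\rho$ with $\sigma\leq\rho\leq\tau$ and $f_1|_\rho\sim f_2|_\rho$. On the summand for $(f_1,f_2)$, the projection is the restriction of $\Hom(K^{f_2},K'^{f_1})$ along the inclusion
\[
(W_\sigma\cap W_\tau,\ W_\sigma\cap W_\tau\cap W_{>\tau})\subset(W_S\cap W_\tau,\ W_S\cap W_\tau\cap W_{>\tau}).
\]
For each flag $\mathbf c$ starting at $\tau$, both $W_\sigma\cap W_{\mathbf c}$ and $W_S\cap W_{\mathbf c}$ are contractible by \eqref{eq:nerve}. So the inclusion is a homology isomorphism, and \eqref{eq:ss} proves the claim.

By Proposition \ref{prop:local}, the cohomology sheaf of $\M$ is the constant sheaf $\F$ on the closed subset $\PP_0=\{(e,e)\}$. [The maps between its stalks are isomorphisms, since they are so after restriction to an $n$-simplex.]

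Let $O\supset\PP_0$ be the open set of pairs that have a common face. Such a pair has a largest common face, and a potential on the star of that face gives $\M_d$ an integer grading. These gradings are compatible with restriction. Thus $\M|_O$ is a bounded $\Z$-graded complex of flabby sheaves whose only cohomology sheaf is $\F_{\PP_0}$, in degree $0$. The section $1$ is therefore represented by a cocycle in $\M(O)$.

Finally, $\M(\PP)\to\M(O)$ is a surjective quasi-isomorphism, so the cocycle lifts. Indeed, Mayer--Vietoris and induction on the size of $U$ show that $\M(U)$ is acyclic for each open $U$ disjoint from $\PP_0$. Apply Mayer--Vietoris once more to $\PP=O\cup(\PP\setminus\PP_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
For a $\sim$-class $\mathbf e\subset L(\sigma)$, put $K^{\mathbf e}=\bigoplus_{e\in\mathbf e}K^e$. The blocks of $\phi$ give a cocycle $\phi^{\mathbf e}\in\Hom(K^{\mathbf e},K'^{\mathbf e})$. At a vertex of $W_\sigma\cap W_\tau$ with $\dim\tau=n$, it is block triangular with quasi-isomorphisms on the diagonal. So it induces an isomorphism $H(K^{\mathbf e})\to H(K'^{\mathbf e})$.

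Let $\A(\phi)$ be generated by the generators of $\A(K)$ and $\A(K')$, together with a generator $\xi^s_{pq}$ of degree $\mu(p)-\mu(q)+\dim s$ whenever $p\in B'_{v_0}$, $q\in B_{v_k}$ and $p\succ_{\lambda(s)}q$. Let $\Xi_s$ be the matrix with these generators as entries, with the entries of $\phi$ where $p\sim_{\lambda(s)}q$, and with zeros elsewhere. Set
\[
\dd\Xi=\delta\Xi+X'\Xi+\Xi X.
\]
Since $D\phi=0$, the proofs of Theorem \ref{thm:d2} and Proposition \ref{prop:layers} show that $\A(\phi)$ is a layered DGA. The summand of a layer belonging to $\mathbf e\succ\mathbf e'$ is dual to the cone of
\begin{align*}
\Hom(K^{\mathbf e'},K^{\mathbf e})\oplus\Hom(K'^{\mathbf e'},K'^{\mathbf e})&\to\Hom(K^{\mathbf e'},K'^{\mathbf e}),\\
(\psi,\psi')&\mapsto\phi^{\mathbf e}\psi+\psi'\phi^{\mathbf e'},
\end{align*}
taken on $(W_\sigma,\dd_-W_\sigma)$. Each of the two components is a quasi-isomorphism by \eqref{eq:ss}. So Lemma \ref{lem:layer}(3) applies to both inclusions $\A(K)\to\A(\phi)\leftarrow\A(K')$.
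\end{proof}

\section{Matrices from holomorphic disks}\label{sec:disks}

\subsection{Legendrian contact homology}
Write $\A_{LCH}$ for the LCH DGA of $L$. A Reeb chord $c$ between regular points is a critical point of the difference of two local height functions. Its {\bf index} is the Morse index of this point, and its length $\ell(c)$ is the critical value. We use three facts.

\begin{enumerate}
\item[(H1)] The differential counts rigid $J$-holomorphic disks in $T^*M$ with one positive puncture. Here $J$ is generic among compatible structures that are standard near each double point, in coordinates where both branches are analytic. The equivalence class of the DGA is independent of $J$ and is invariant under isotopy \cite{EES}. A disk from $c$ to $c_1\cdots c_k$ has area $\ell(c)-\sum\ell(c_i)>0$, and it is rigid when $|c|-\sum|c_i|=1$. The degree $|c|$ is the index minus $1$, plus the difference of the potentials at the upper and lower ends. Any integer potential defined along the boundary of the disk may be used.
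\item[(H2)] Let a ball be centered on a Lagrangian and meet it in an embedded disk. Suppose that a non-constant holomorphic disk passes through the center, and that inside the ball its boundary lies on this Lagrangian. Then its area has a positive lower bound \cite{Si}. The bound is uniform for compact families of balls, and for $J$ in a $C^0$-neighborhood of a fixed $J_0$.
\item[(H3)] Let $f<g$ be functions with $g-f$ Morse. The chords from $j^1f$ to $j^1g$ span a Floer complex that is filtered homotopy equivalent to the Morse complex of $g-f$ \cite{Fl}. So there is a unique non-zero cocycle $u$ supported on chords of index $0$, and $u=1$ on the absolute minimum if that is unique. For generic $f<g<h$, the count of triangles induces the cup product \cite{FO}. Hence
\begin{equation}\label{eq:unit}
u(c)=\sum\langle\dd c,c'c''\rangle\,u(c')u(c'')
\end{equation}
for each chord $c$ from $j^1f$ to $j^1h$, where $c'$ runs from $j^1g$ to $j^1h$ and $c''$ from $j^1f$ to $j^1g$.
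\end{enumerate}

A structure as in (H1) can be found $C^0$-close to $J_0$, by making $J_0$ constant in small Darboux charts where both branches are linear. One $J$ can serve for finitely many links, provided that links with a common double point agree near it. [Cutting off a variation of $J$ near finitely many points changes its pairing with a cokernel element arbitrarily little. So the transversality argument of \cite{EES} is unaffected.] Below, all links are chosen before $J$.

\subsection{Probes}
Translate $L$ so that $z>1$ on it. In the proof of Lemma \ref{lem:thom} we introduce finitely many model Legendrians, which depend only on $L$. Everything in this section is done at once for $L$ and for these models. Fix a metric on $M$, a number $r_0$ below the injectivity radius, and $N$ so large that $|y|<N-1$ and $z<Nr_0/4$ on all of these Legendrians. Let $\ell_0>0$ be a lower bound for the lengths of their chords.

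Let $W^j$, $j\geq1$, be triangulations of $M$ with mesh tending to $0$. We take each to be a barycentric subdivision, with its vertices ordered by dimension. We usually omit $j$, and $o(1)$ denotes a quantity that tends to $0$ as $j\to\infty$, uniformly in the simplices.

For each vertex $v$, choose a regular value $x_v$ of $\pi$ at distance $o(1)$ from $v$, and put $B_v=\pi^{-1}(x_v)$. The {\bf probe} $f_v$ is a generic smoothing of
\[
-N\min(\dist(x_v,\cdot),r_0)+\kappa_v.
\]
The constants $\kappa_v=o(1)$ are chosen so that $f_v<f_{v'}$ for each edge $[vv']$. Near $x_v$ we smooth by replacing $\dist$ with $\sqrt{\dist^2+\varsigma^2}$. For small enough $\varsigma$ the following hold.
\begin{enumerate}
\item[(P1)] We have $|df_v|>N-\frac12$ at distances between $o(1)$ and $r_0/2$ from $x_v$.
\item[(P2)] Within distance $r_0/2$ of $x_v$, there is exactly one chord from $j^1f_v$ to $L$ for each $p\in B_v$. We call it $p$ as well. It has index $0$ and length $\ell(p)=z(p)+o(1)$, and these lengths are distinct. All other chords from $j^1f_v$ to $L$ are longer than $Nr_0/2$.
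\end{enumerate}
The {\bf action} of a triple $(s,p,q)$ is $\act=\ell(p)-\ell(q)$.

For $s=[v_0\ldots v_k]$, consider the link formed by $L$ and the $j^1f_{v_i}$. Its components are stacked in order of height. For $p\in B_{v_0}$, the words in $\dd p$ that involve every probe have the form $w\,q\,c_k\cdots c_1$. Here $w$ is a word in the chords of $L$, $q\in B_{v_k}$ by (P2), and $c_i$ runs from $j^1f_{v_{i-1}}$ to $j^1f_{v_i}$. Summing over these words, define
\[
Y_s(p,q)=\sum u(c_k)\cdots u(c_1)\,w\ \in\ \A_{LCH}.
\]

\begin{lemma}\label{lem:Y}
We have $\dd Y=\delta Y+YY$. Each word in $Y_s(p,q)$ has degree \eqref{eq:degree} and total length less than $\ell(p)-\ell(q)$.
\end{lemma}

\begin{proof}
The second claim follows from (H1). For the first, take the words of $\dd^2p=0$ that involve every probe, and apply $u$ to the chords between probes. Differentiating $w$ gives $\dd Y$, and differentiating the chord from a probe to $L$ gives $YY$. It remains to differentiate a chord $c$ between two probes. Linear terms of $\dd c$ contribute $0$, since $u$ is a cocycle. Quadratic terms contribute $\delta Y$, by \eqref{eq:unit}. A longer word in chords of index $0$ has degree at most $-3$, while $|\dd c|\geq-2$, so there are no other terms.
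\end{proof}

\subsection{Disks of small area}

\begin{lemma}\label{lem:confine}
For $0<r<r_0/2$ there is $\hbar>0$, independent of the $W^j$, such that the following holds for large $j$. If a disk contributing to $Y_s$ has area less than $2\hbar$, then the part of its boundary on $L$ lies above the $r$-ball about $x_{v_0}$.
\end{lemma}

\begin{proof}
This part of the boundary projects to a path in $M$ that starts within $o(1)$ of $x_{v_0}$. Suppose that the path leaves the ball. Then the boundary has a point whose base distance from $x_{v_0}$ lies in $[r/3,2r/3]$, and whose distance from the finitely many double points of $L$ is bounded below in terms of $r$. By (P1), a ball of fixed size about this point misses the probes of $s$. Apply (H2).
\end{proof}

We always take $2\hbar\leq\ell_0$. A {\bf cluster} above an open set $U\subset M$ is an open and closed subset of $\pi^{-1}(U)$.

\begin{lemma}\label{lem:cluster}
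Let $C\subset U$ be compact. There is $\hbar>0$ such that the following hold for each cluster $O$ above $U$ and for large $j$.
\begin{enumerate}
\item If $s\subset C$, $\ell(p)-\ell(q)<2\hbar$, and exactly one of $p,q$ lies in $O$, then $Y_s(p,q)=0$.
\item Suppose that above each point of a compact set $C'\subset C$, the heights of $O$ differ by less than $\hbar$. Then, on the simplices in $C'$, the block $K^O$ of $Y$ with $p,q\in O$ is a local system. It is $\Z$-graded by any integer potential on $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:confine} with $2r$ less than the distance from $C$ to $M\setminus U$. When $\ell(p)-\ell(q)<2\hbar$, the word $w$ is empty, and the boundary on $L$ is a path from $p$ to $q$ above $U$. This proves (1), and the claim about gradings. In (2), the entries are constants. The equation $\delta K^O+K^OK^O=0$ follows from Lemma \ref{lem:Y} and (1), since non-zero entries of $Y$ have positive action.

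It remains to show that edges give quasi-isomorphisms. Let $f<g$ be the probes of an edge, and take $\kappa=o(1)$ with $\kappa>g-f$. Add two probes $f'$ and $g'$ that are very close in $C^\infty$ to $f+\kappa$ and $g+\kappa$. The preceding discussion applies to the simplex $f<g<f'<g'$, and gives chain homotopies
\[
K^O_{[fg]}K^O_{[gf']}\simeq K^O_{[ff']},\qquad K^O_{[gf']}K^O_{[f'g']}\simeq K^O_{[gg']}.
\]
So it suffices to show that $K^O_{[ff']}$, and likewise $K^O_{[gg']}$, is invertible.

As $f'\to f+\kappa$, the areas of the triangles counted by the $(p,q)$-entry tend to $\ell(p)-\ell(q)$. Hence the matrix is triangular. For a diagonal entry, choose a Morse function $h$ with a single local minimum, at the chord $p$, such that $L^\flat=j^1(f+h)$ agrees with $L$ near the end of that chord. The triangles in question have arbitrarily small area. By (H2), applied along the boundary of a small common neighborhood, their boundary on $L$ or on $L^\flat$ stays in that neighborhood. So the count is the same for $L$ and $L^\flat$. For $L^\flat$ it is $1$, by \eqref{eq:unit}.
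\end{proof}

In particular, a cluster consisting of one regular sheet has $K^O=\mathbf 1$.

\subsection{The coefficient of a Reeb chord}
Simplicial approximation gives chain maps $\alpha_j$ from singular chains on $M$ to simplicial chains on $W^j$, which preserve the augmentation and move supports by $o(1)$.

Let $c$ be a chord of $L$, and let $h$ be the difference of the two local height functions. Let $\Delta_c$ be a singular chain representing a small descending disk of $h$ at $c$. For a chain $\Delta$ in the domain of $h$, put
\[
Y(\Delta)=\sum_{s\in\alpha_j\Delta}Y_s(p,q),
\]
where $p$ lies on the upper sheet and $q$ on the lower sheet.

\begin{lemma}\label{lem:thom}
For large $j$, $Y(\Delta_c)$ equals $c$ plus words in chords shorter than $c$.
\end{lemma}

\begin{proof}
All triples in the sum have action at most $\ell(c)+o(1)$. A word containing a chord of length at least $\ell(c)$ is therefore a single chord, and its disks have area $o(1)$. By Lemma \ref{lem:confine}, their boundary on $L$ stays on the two sheets above a small neighborhood of $\Delta_c$. So the chord is $c$. Moreover, its coefficient is unchanged if we replace $L$ by a {\bf model} $j^1g\sqcup j^1(g+h)$, where $g>1$ and $h>0$ extend the local functions to $M$. We show by induction on the index $k$ of $c$ that this coefficient is $1$.

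If $k=0$, choose $h$ with no other local minimum. For a vertex $v$ near $c$, apply \eqref{eq:unit} to $f_v<g<g+h$ and the chord $p$. By (P2), it reads $1=\langle\dd p,cq\rangle$, as required.

If $k>0$, choose $h$ so that $c$ forms a canceling pair with a critical point $c'$ of index $k-1$, and no other critical point has its value in $[\ell(c'),\ell(c)]$. [Create such a pair in any Morse function. Match the germ at $c$ by the Morse lemma and a diffeomorphism of $M$, and then reparametrize the values.] For the model, $Y(\Delta)$ is defined for all singular chains and is linear in the chords. It is a chain map, by Lemma \ref{lem:Y} and because both components have $K^O=\mathbf 1$.

Since the pair cancels, there are chains $\Delta'$ in $\{h<\ell(c)\}$ and $\Delta''$ in $\{h<\ell(c')\}$ with $\dd(\Delta_c+\Delta')=\Delta_{c'}+\Delta''$. For large $j$, induction and the bound on lengths give
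\[
1=\langle Y(\Delta_{c'}+\Delta''),c'\rangle=\langle\dd Y(\Delta_c+\Delta'),c'\rangle=\langle Y(\Delta_c),c\rangle\,\langle\dd c,c'\rangle.\qedhere
\]
\end{proof}

\section{The isomorphism with Legendrian contact homology}\label{sec:iso}

\subsection{A rank estimate}
For an interval $I$ of length at most $\ell_0$, let $E_jI$ be the space of cochains spanned by the triples with action in $I$. Give it the differential $\phi\mapsto\delta\phi+Y\phi+\phi Y$, where terms with action beyond $I$ are discarded. This does not lower action. By Lemma \ref{lem:Y}, it involves only constant entries of $Y$ and squares to zero.

\begin{proposition}\label{prop:rank}
Let $0<a<b$ and $\eta>0$, with $b+\eta-a<\ell_0$. For large $j$, the rank of the natural map
\[
H(E_j(a+\eta,b+\eta])\to H(E_j(a,b])
\]
is at most the number of Reeb chords of $L$ with length in $(a,b]$.
\end{proposition}

\begin{proof}
We ignore gradings, by viewing all complexes as $1$-periodic and counting dimensions in one degree. Suppose that the bound fails for infinitely many $j$, and choose a non-principal ultrafilter $\mathcal U$ containing this set of indices. Let $I\subset(0,\infty)$ be an open interval of length $\ell_0$ containing $[a,b+\eta]$.

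\smallskip
\noindent{\bf Step 1.} {\it A limiting sheaf.}
Let $s^*\subset M$ be the closed dual block of a simplex $s$. In $E_jI$, replace each triple by the constant sheaf on $s^*\times\{t\geq\act\}\subset M\times I$. The differential shrinks these sets, so we obtain a complex of sheaves $\HH_j$. Let
\[
\HH=\operatorname*{colim}_{S\in\mathcal U}\ \prod_{j\in S}\HH_j
\]
be the derived ultraproduct. This operation is exact and commutes with restriction to open sets. By (S1), any bound on $\MS(\HH_j)$ that holds on a fixed open set for large $j$ also holds for $\HH$. In particular, $\HH$ is monotone in the direction $\partial_t$.

\smallskip
\noindent{\bf Step 2.} {\it The stalk of $R\Gamma_{\{t\geq t_0\}}\HH$ at $(x_0,t_0)$ has dimension equal to the number of chords of length $t_0$ above $x_0$.}
Above a small ball about $x_0$, the Legendrian splits into clusters $O_i$, one around each point $p_i$ of the fiber. Take $\hbar$ from Lemma \ref{lem:cluster}. Shrink the ball until the variation of $z$ on each $O_i$ is much smaller than $\hbar$, and than all non-zero differences among $t_0$, the ends of $I$, and the numbers $t_{ii'}=z(p_i)-z(p_{i'})$.

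Consider the triples with $p\in O_i$ and $q\in O_{i'}$. Near $(x_0,t_0)$, those with $t_{ii'}>t_0$ contribute nothing. Those with $t_{ii'}<t_0$ form a quotient complex that is constant in $t$, and this does not affect the stalk in question. By Lemma \ref{lem:cluster}(1), the rest form a direct sum of complexes $\HH_j^{ii'}$, one for each pair with $t_{ii'}=t_0$. Let $\HH^{ii'}$ be their ultraproducts.

The complex $\HH^{ii'}$ is locally constant off
\[
\Sigma=\{(\pi(p),z(p)-z(q)) : p\in O_i,\ q\in O_{i'},\ \pi(p)=\pi(q)\}.
\]
To see this near $(x,t)\notin\Sigma$, split $L$ again into clusters around the fiber above $x$. On a fixed neighborhood, $\HH_j^{ii'}$ is then an iterated extension of complexes that are constant in $t$. Their stalks are complexes $\Hom(K^{O'},K^O)$ on single simplices, and the maps to nearby stalks are restrictions to faces. These are quasi-isomorphisms by Lemma \ref{lem:cluster}(2) and \eqref{eq:ss}.

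By (F2) and the finiteness of the fibers, Lemma \ref{lem:slope} applies to $\HH^{ii'}$ with $y_0=y(p_i)-y(p_{i'})$. If $y_0\neq0$, then $dt$ is not in the microsupport, and the summand contributes $0$. If $y_0=0$, then $p_i$ and $p_{i'}$ are the ends of a chord, and $\Sigma$ is the graph of a function $h$ with a non-degenerate critical point at $x_0$. The complex $\HH^{ii'}$ is zero below the graph. Above the graph it has rank one, since an ultrapower of the finite field $\F$ is $\F$. As it is monotone, it is $\F_{\{t\geq h\}}$. Its contribution is the local Morse cohomology of $h$, which has dimension one.

\smallskip
\noindent{\bf Step 3.} {\it Pushing forward.}
Let $G$ be the direct image of $\HH$ on $I$. It is monotone. By Step 2 and proper base change, $(R\Gamma_{\{t\geq t_0\}}G)_{t_0}$ has dimension equal to the number of chords of length $t_0$. So $G$ is locally constant away from the chord lengths, and $\dim H([a,b],\{a\};G)$ is at most the number of chords with length in $(a,b]$.

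Cohomology on compact sets commutes with filtered colimits, and the $s^*$ are contractible. Therefore
\[
H([a,b],\{a\};G)=\operatorname*{colim}_{\eta'\to0}\ \prod\nolimits_{\mathcal U}H(E_j[a+\eta',b+\eta')).
\]
The ultraproduct of the maps in the proposition factors through this space. This contradicts the choice of $\mathcal U$.
\end{proof}

\subsection{Local data from holomorphic disks}\label{ssec:handles}
Let $t_\sigma:M\to[0,1]$ be the coordinate of the barycenter of $\sigma$ in the barycentric subdivision. For $p\in\pi^{-1}(\st\sigma)$, let $p|_\sigma$ be the sheet above $\sigma$ whose star contains $p$. For $(p,q)\in L\times_ML$ above $x$, put
\[
T(p,q)=\sum_{\rho\,:\,t_\rho(x)>0,\ p\sim_\rho q}t_\rho(x).
\]
This function is continuous, and it equals $1$ exactly when $z(p)=z(q)$. By compactness, we can choose $0<\beta<1$ and then $0<\epsilon<\ell_0/8$ so that
\begin{equation}\label{eq:beta}
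\begin{aligned}
T\geq\beta\ &\Rightarrow\ |z(p)-z(q)|<\ell_0/2,\\
T\leq\beta\ &\Rightarrow\ |z(p)-z(q)|>4\epsilon.
\end{aligned}
\end{equation}

Next choose positive numbers $\theta_0,\ldots,\theta_n$ in turn, with sum less than $1$. Once $\theta_i$ is chosen, let $\hbar_i$ be a constant from Lemma \ref{lem:cluster} for all the sets $\{t_\sigma\geq\theta_i\}\subset\st\sigma$ with $\dim\sigma=i$. Take the later numbers so small that
\begin{equation}\label{eq:theta}
T\geq1-\theta_{i+1}-\cdots-\theta_n\ \Rightarrow\ |z(p)-z(q)|<\min(\hbar_i,\epsilon/2).
\end{equation}
Writing $\theta_\sigma=\theta_{\dim\sigma}$, set
\[
W_\sigma=\{t_\sigma\geq\theta_\sigma,\ \ t_\tau\leq\theta_\tau\text{ for all }\tau>\sigma\}.
\]
A point lies in $W_\sigma$ for the largest $\sigma$ with $t_\sigma>\theta_\sigma$. Hence these sets cover $M$, and $\dd_-W_\sigma=W_\sigma\cap\{t_\sigma=\theta_\sigma\}$. They meet only along flags. For a flag $\sigma_0<\cdots<\sigma_k$, the intersection is star-shaped about the point supported on the flag with $t_{\sigma_i}=\theta_{\sigma_i}$ for $i\geq1$.

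For a set $S$ of simplices, let $t_S=\sum_{\rho\in S}t_\rho$. Choose the $W^j$ to be linear subdivisions in which all the $W_\sigma$ and $\{t_S\geq\beta\}$ are subcomplexes. Each $W^j$ is then a handle complex.

Label $p\in B_v$ by $p|_{\nu(v)}$, and take its degree to be the value of the potential at $p$. Above $W_\sigma$, pairs with $p\sim_\sigma q$ satisfy the hypothesis of \eqref{eq:theta} for $i=\dim\sigma$. Pairs with $p\succ_\sigma q$ have $z(p)-z(q)>2\gamma$ for some fixed $0<\gamma<\epsilon$, by compactness.

For large $j$, Lemma \ref{lem:cluster}(2) shows that the clusters $\st e$ give local systems $K^e$ on $W_\sigma$. They satisfy (D2), because an $n$-simplex meets each fiber at most once. For $s\subset W_\sigma$, the entry $Y_s(p,q)$ vanishes if $q\succ_\sigma p$, since the action is negative. It also vanishes if $p\sim_\sigma q$ and $p|_\sigma\neq q|_\sigma$, by Lemma \ref{lem:cluster}(1). Thus $Y$ satisfies \eqref{eq:shape}, and (D1) follows. We have found local data $K$ and a DGA map
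\[
\Phi:\A(K)\to\A_{LCH},\qquad x^s_{pq}\mapsto Y_s(p,q).
\]
For large $j$, every generator of $\A(K)$ has action greater than $\gamma$, and every triple of action at least $\epsilon$ is a generator. Define the action of a word to be the sum of the actions, or lengths, of its letters. Then neither $\dd$ nor $\Phi$ raises action.

\begin{lemma}\label{lem:collar}
For large $j$, there is a sub-DGA $\B\subset\A(K)$, generated by some of the $x^s_{pq}$, that is isomorphic to a stabilization of $\F$. Its generators have action less than $2\ell_0/3$, and they include all generators of action at most $3\epsilon$.
\end{lemma}

\begin{proof}
For a generator $x^s_{pq}$ above $\sigma$, let $S=\{\rho<\sigma: p\sim_\rho q\}$. Put the generator in $\B$ if $t_S\geq\beta$ on $s$. Any sequence of generators with $j\to\infty$ has a subsequence, with $\sigma$ and $S$ fixed, that converges to a point of $L\times_ML$ above $W_\sigma$ at which $T=t_S$. So the bounds on action follow from \eqref{eq:beta}.

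Let $x^s_{pq}\in\B$, and let $x^{s'}_{p'q'}$ occur in its differential, with associated $\sigma'$ and $S'$. Above $\sigma$, both $p'$ and $q'$ lie between $p$ and $q$. So $p'\sim_\rho q'$ for each $\rho\in S$. If $t_\rho>0$ somewhere on $s'$, then $\rho$ is comparable with $\sigma'$. Since $p'\succ_{\sigma'}q'$, we must have $\rho<\sigma'$, and so $\rho\in S'$. Hence $t_{S'}\geq t_S\geq\beta$ on $s'$, and $\B$ is a sub-DGA.

The layers of $\B$ are as in \eqref{eq:layer}, with $W_\sigma$ replaced by $Z=W_\sigma\cap\{t_S\geq\beta\}$. The set $Z$ deformation retracts onto $Z\cap\dd_-W_\sigma$: decrease $t_\sigma$ to $\theta_\sigma$, while scaling up the coordinates in $S$. So the layers are acyclic by \eqref{eq:ss}, and Lemma \ref{lem:layer}(1) applies.
\end{proof}

\subsection{Canceling generators}
We need a variant of Barannikov's normal form \cite{Ba}.

\begin{lemma}\label{lem:normal}
Let $Q$ be a finite-dimensional graded vector space with a basis whose elements have real actions. Let $d:Q\to Q$ have degree $-1$ and not raise action, and suppose that $d^2$ lowers action by at least $\gamma$. Let $0<\eta<\gamma$. After a filtered change of basis, the basis consists of {\bf pairs} $(x,y)$ with $0\leq\act(x)-\act(y)\leq\eta$, and of {\bf singles}. Modulo terms that lower action by at least $\gamma-\eta$, we have $dx=y$ and $dy=0$, while $d$ maps singles to sums of singles and lowers their action by more than $\eta$.
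\end{lemma}

\begin{proof}
Among the non-zero entries $\langle dx,y\rangle$, choose one that minimizes $\act(x)-\act(y)$. If there is none, or if the minimum exceeds $\eta$, we are done. We may take $x\neq y$, since the action-preserving part of $d$ is nilpotent. Replace $y$ by $dx$, and then replace each other basis element $v\neq x,y$ by $v+\langle dv,y\rangle x$. By minimality, these changes are filtered.

Now $dy=d^2x$, $\langle dv,y\rangle=0$, and $\langle dv,x\rangle=\langle d^2v,y\rangle$. So the pair splits off, modulo terms of the allowed kind. On the span of the other basis elements, the projection $d'$ of $d$ has square equal to the projection of $d^2$. Continue with $d'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Local data exist by Section \ref{ssec:handles}. By Theorem \ref{thm:ind}, it suffices to show that $\A=\A(K)$ is equivalent to $\A_{LCH}$ for those data and one large $j$.

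\smallskip
\noindent{\bf Step 1.} {\it Layering by action.}
For each chord $c$, take $\Delta_c$ so small that $h>\ell_0/2$ on it. The two sheets at $c$ are clusters above a neighborhood of $\Delta_c$. Decrease $\gamma$ so that it is less than the constants of Lemma \ref{lem:cluster} for these clusters.

Choose $0=a_0<a_1<\cdots<a_r$ with steps less than $\gamma/4$, with $a_r>\max_Lz$, and with $a_{i_0}=2\epsilon$ for some $i_0$. Arrange that no $a_i$ is a chord length, that chords with lengths in the same interval $(a_{i-1},a_i)$ have equal length, and that $h<a_{i-1}$ on $\dd\Delta_c$ for these chords. Choose $\eta<\gamma/4$ smaller than the distance from each $a_i$ to each chord length. None of these choices depends on $j$.

Let $Q$ be the span of the generators of $\A$, and let $d$ be the part of $\dd$ of word length one. Each letter in a longer word of $\dd x$ has action at most $\act(x)-\gamma$. Since $\dd^2=0$, the map $d^2$ lowers action by at least $\gamma$. Apply Lemma \ref{lem:normal}. Let $Q_i$ be spanned by the singles with action in $(a_{i-1},a_i]$, and by the pairs $(x,y)$ with $\act(y)$ in this interval.

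Actions in $Q_i$ lie in $(a_{i-1},a_i+\eta]$. All error terms, and all letters of non-linear terms, in $\dd Q_i$ have action below $a_{i-1}$. So the $Q_i$ form a layering. Layer $\A_{LCH}$ by the same intervals; its layers have zero differential. The map $\Phi$ is layered, because it does not raise action.

\smallskip
\noindent{\bf Step 2.} {\it For $i>i_0$, the map $\Phi$ is a quasi-isomorphism on the $i$-th layer.}
Divide $(a_{i-1},a_i]$ into intervals $(b',b]$ of length less than $\eta/2$ whose ends are not chord lengths. Take $\eta'<\eta/2$ smaller than the distance from these ends to the chord lengths. In this range all triples are generators, and entries of $X$ and $Y$ of action at most $\gamma$ are the same constants. So the map of subquotients of $(Q,d)$,
\[
Q(b'-\eta',b]\to Q(b',b+\eta'],
\]
is dual to a map as in Proposition \ref{prop:rank}. The singles with action in $(b',b]$ span a direct summand of both complexes with zero differential. For large $j$, their number is thus at most the number of chords with length in $(b',b]$. Hence $\dim H(Q_i)$ is at most the number of chords in the $i$-th layer.

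Let $c$ be one of these chords. Define $X(\Delta_c)\in Q$ by the formula for $Y(\Delta_c)$, with $X$ in place of $Y$. Its action is less than $a_i$. Each of the two sheets has $K^O=\mathbf 1$. By Lemma \ref{lem:cluster}(1), $dX(\Delta_c)$ therefore equals $X(\dd\Delta_c)$ plus terms whose action is lower by at least $\gamma$. All of these terms have action below $a_{i-1}$. So $X(\Delta_c)$ gives a cycle in $Q_i$, and by Lemma \ref{lem:thom} this cycle maps to $c$. Thus $\Phi$ is onto on the homology of the layer, and the bound on dimension shows that it is bijective.

\smallskip
\noindent{\bf Step 3.} {\it The lowest layers.}
Put $\C=\A_{\leq i_0}$, and choose $i_1$ with $2\ell_0/3\leq a_{i_1}<\ell_0$. Lemma \ref{lem:collar} gives
\[
\C\subset\B\subset\A_{\leq i_1}.
\]
The layers with $i_0<i\leq i_1$ are acyclic by Step 2. By Lemma \ref{lem:layer}(1), $\C$ is a retract of $\A_{\leq i_1}$, and hence of $\B$. By Lemma \ref{lem:retract}, a stabilization of $\C$ is tamely isomorphic to a stabilization of $\F$.

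Stabilize $\A$ by the same generators, extend $\Phi$ by zero on them, and make this tame change of generators. The stabilized $\C$ is now a single acyclic layer, which $\Phi$ sends into $\F$. Together with Step 2, Lemma \ref{lem:layer}(3) shows that $\A$ is equivalent to $\A_{LCH}$.
\end{proof}

\section{Examples and consequences}\label{sec:ex}

\subsection{Computing from a triangulation}

\begin{proposition}\label{prop:standard}
Local data exist on the standard handle complex, with $K^e_s=0$ whenever $\dim s\geq2$.
\end{proposition}

\begin{proof}
Start with local data $K$ on any handle complex $W$. To a flag $\mathbf c$, assign the set of pairs $(s,p)$ with $s\subset W_{\mathbf c}$ and $p\in B_{v_0}$. Label $(s,p)$ by $p|_{\max\mathbf c}$, and add $\dim s$ to the degree of $p$. For $\sigma\in\mathbf c$ and $e\in L(\sigma)$, take the complex at $\mathbf c$ to be $C(W_{\mathbf c};K^e)$, and take the edge maps to be restrictions. These compose strictly, and they are quasi-isomorphisms by \eqref{eq:ss}. Conditions (D1) and (D2) are inherited from $K$.
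\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We first recover the Maslov potentials. An $(n-1)$-simplex $e$ of $L$ is a face of two $n$-simplices, $f_1$ and $f_2$. If they lie above different simplices of $M$, then (D1) gives $H(K^{f_1})\cong H(K^e)\cong H(K^{f_2})$, so their potentials agree. Otherwise, say $f_1\succ f_2$. Then $K^e$ is zero on the opposite side of $\pi(e)$, so it is acyclic, and the potential on $f_1$ exceeds that on $f_2$ by one. These rules determine the potentials on all stars, the number $m(L)$, and the possible choices of $\mu$.

Definition \ref{def:data} now involves only the given information. There are countably many candidates for local data on the standard handle complex, and each can be tested by a finite computation. By Proposition \ref{prop:standard}, a search finds a solution. By Theorem \ref{thm:main}, any solution gives the LCH DGA. For the last statement, transport the triangulation, the potential and the local data by the homeomorphisms.
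\end{proof}

\subsection{Examples of local data}
Since every solution of (D1) and (D2) gives the correct DGA, it is enough to guess one.

\begin{example}[Cusp edges]
Suppose that the front is mild and that the cusp locus is a subcomplex. Let $B_v$ be the set of regular sheets above $\nu(v)$, and put $K^e=\mathbf 1$ for regular $e$. For $e$ in the cusp locus, the space $V_v$ is $\F^2$ or $0$. On simplices whose first and last spaces are non-zero, set
\[
K^e_{[v_0]}=\begin{bmatrix}0&1\\0&0\end{bmatrix},\qquad K^e_{[v_0v_1]}=I,\qquad
K^e_{[v_0v_1v_2]}=\begin{bmatrix}0&0\\1&0\end{bmatrix}\ \text{ if }V_{v_1}=0,
\]
and let all other values be $0$. One checks $\delta K^e+K^eK^e=0$ directly, since only simplices of dimension at most $4$ are involved. The first matrix is the block used for cusps in \cite{RS1}.
\end{example}

In general, regular sheets have multiplicity $1$ and cusp edges have multiplicity $0$. A swallowtail point has multiplicity $1$, by (D1) applied on the side with a single sheet. So for a generic surface, Proposition \ref{prop:layers} gives the generators of \cite{RS1}. Higher multiplicities also occur.

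\begin{example}[A branch point]
Consider the $D_4^-$ front $x=\omega^2$, $z=\frac23\operatorname{Re}\omega^3$, where $\omega\in\mathbb C$. Its two sheets cross along three rays, which bound three sectors. Let $e$ be the branch point, lying above the vertex $\sigma$, and let $l_1,l_2,l_3$ be the non-zero vectors of $\F^2$.

At each vertex $v$ of $W_\sigma$, identify $B_v$ with a basis of $\F^2$ as follows. If $v$ lies in the handle of a simplex inside the $i$-th sector, the upper sheet is $l_i$. If $v$ lies in the handle of an edge between sectors $i$ and $i'$, the basis is $\{l_i,l_{i'}\}$, where $l_i$ is the sheet that is on top in sector $i$. The remaining choices are arbitrary. Let $K^e$ be the change of basis matrix on edges, and zero on all other simplices. With $K^f=\mathbf 1$ for regular $f$, conditions (D1) and (D2) hold, and $r(e)=2$. These three lines are familiar from the sheaf theory of such surfaces \cite{TZ}.
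\end{example}

\begin{remark}\label{rem:Wu}
Singularities beyond cusp edges can be unavoidable. If $L\subset J^1\R^n$ is orientable and has a mild front, then $\pi$ is a fold map, so $L$ is stably parallelizable \cite{El}. The $5$-manifold $SU(3)/SO(3)$ is orientable with $w_2\neq0$, and its complexified tangent bundle is trivial. By Gromov's $h$-principle it has Legendrian embeddings in $J^1\R^5$, and none of them has a mild front. Theorem \ref{thm:main} applies to each of them after a small isotopy.
\end{remark}

\end{document}
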